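\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{assump}[equation]{Assumption}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Symp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hyp}{\mathbf H}
\newcommand{\Fl}{\mathcal F}
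\newcommand{\ap}{\mathfrak a^+}
\newcommand{\step}[2]{\medskip\noindent\emph{#1. #2}}

\begin{document}

\title[Clifford-Klein forms in real rank two]{Compact Clifford-Klein forms of homogeneous spaces\\ of simple Lie groups of real rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple Lie group of real rank two, and let $H$ be any closed subgroup that is neither compact nor cocompact. We determine exactly when $G/H$ has a compact Clifford-Klein form. This happens only if $G$ is locally isomorphic to $\SO(2,2m)$ or $\SU(2,2m)$, and then there is always a standard form. This extends the classification of Oh and Witte from $\SO(2,n)$ to all simple groups of real rank two, removes the assumption that $H$ is connected, and proves Kobayashi's conjecture for these groups. We also show that the pseudo-Riemannian hyperbolic spaces $\Hyp^{4,2}_\R$ and $\Hyp^{8,6}_\R$ have no compact quotients, and we determine which complex and quaternionic pseudo-Riemannian hyperbolic spaces have them.
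\end{abstract}

\maketitle

\section{Introduction}

\begin{assump}
The letter $G$ always denotes a connected, simple Lie group with finite center, and $\SO(p,q)$ means the identity component of the orthogonal group. Our statements are not affected by finite covers, so we may choose $G$ freely within its local isomorphism class. Subgroups are not assumed to be connected or reductive.
\end{assump}

\begin{defn}
Let $H$ be a closed subgroup of $G$. A \emph{compact Clifford-Klein form} of $G/H$ is a compact quotient $\Gamma\backslash G/H$, where $\Gamma$ is a discrete subgroup of $G$ acting properly on $G/H$. It is \emph{standard} if $\Gamma$ is a cocompact lattice in a reductive subgroup of $G$.
\end{defn}

Such forms exist if $H$ is compact or cocompact, and in real rank one there are no other examples. In real rank two, Kulkarni \cite{Kul} and Kobayashi \cite{Ko89} obtained examples from the subgroups
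\begin{equation}\label{four}
\SO(1,2m),\ \SU(1,m)\subset\SO(2,2m),\qquad \SU(1,2m),\ \Symp(1,m)\subset\SU(2,2m).
\end{equation}
Oh and Witte \cite{OW} found all connected $H\subset\SO(2,2m)$ for which there is a compact form, and Iozzi and Witte Morris \cite{IW} did the same for $\SU(2,2m)$. These papers also treat $\SL(3,\F)$ for $\F=\R,\C,\HH$, and they reduce the problem for $\SO(2,2m+1)$ and $\SU(2,2m+1)$ to three families of spaces. Those three families have since been excluded by Kassel and Tholozan \cite{KT} and by Kassel, Morita and Tholozan \cite{KMT}.

For the other groups of real rank two, we know of results only for particular classes of subgroups. For example, \cite{KMT} excludes $\Symp(2,n)/\Symp(1,n)$ when $24\nmid n$, and Li \cite{Li} recently excluded $G_{2(2)}/\SU(2,1)$. We settle the problem for every simple $G$ of real rank two and every closed $H$.

\begin{defn}\label{regular}
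Let $\mu$ be the Cartan projection (see \ref{cartan}), and let $\alpha$ be a simple real root. A closed, noncompact subgroup $L$ of $G$ is \emph{$\alpha$-regular} if it is compactly generated and there are $c,c'>0$ with
\[
\alpha(\mu(l))\ge c|l|-c'\qquad\text{for all } l\in L,
\]
where $|l|$ is the word length. (For discrete $L$, this is the Anosov condition.) Such a subgroup has a \emph{limit set} in the flag manifold associated to $\alpha$ (see \ref{KLP}).

For $\SO(2,n)$ and $\SU(2,n)$, the two flag manifolds consist of the null lines and of the totally isotropic planes. A compact set of null lines is an \emph{ovoid} if each totally isotropic plane contains exactly one of them. A compact set of totally isotropic planes is a \emph{spread} if each null line lies in exactly one of them.
\end{defn}

\begin{thm}\label{main}
Assume that $G$ has real rank two. For a closed subgroup $H$, such that neither $H$ nor $G/H$ is compact, the following are equivalent.
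\begin{enumerate}
\item $G/H$ has a compact Clifford-Klein form.
\item $G$ is locally isomorphic to $\SO(2,2m)$ or $\SU(2,2m)$ with $m\ge2$, and $H$ is $\alpha$-regular for a simple root $\alpha$, with limit set an ovoid or a spread.
\item $G$ is locally isomorphic to one of these groups, and the cocompact lattices of one of the subgroups in \eqref{four} act properly and cocompactly on $G/H$.
\end{enumerate}
\end{thm}

(Recall that $\SU(2,2)$ is locally isomorphic to $\SO(2,4)$.) For instance, no closed subgroup of $\SO(2,2m+1)$ or of $\Symp(2,n)$ gives a compact form, except those that are compact or cocompact. Kobayashi \cite{Ko01} conjectured, for reductive $H$, that a compact form exists only if a standard one does. Condition (3) gives this with no assumption on $H$.

\begin{cor}
If $G$ has real rank two, $H$ is a closed subgroup, and $G/H$ has a compact Clifford-Klein form, then $G/H$ has a standard one.
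\end{cor}

For connected $H$, Theorem~\ref{main} shows that the lists of \cite{OW} and \cite{IW} contain all examples in real rank two. To state them in the form given in \cite[\S1]{IW}, let $d(H)$ be the codimension of a maximal compact subgroup of $H$, and write $H\sim H'$ if $H\subset CH'C$ and $H'\subset CHC$ for some compact $C\subset G$.

\begin{cor}
In the setting of Theorem~\ref{main}, let $H$ be connected. Then $G/H$ has a compact Clifford-Klein form if and only if, up to local isomorphism, $G$ is $\SO(2,2m)$ or $\SU(2,2m)$, and one of the subgroups $H'$ in \eqref{four} satisfies $H\sim H'$ and $d(H)=d(H')$.
\end{cor}

Our treatment of $\Symp(2,n)$ and $G_{2(2)}$ also works in higher rank. For $\F=\R,\C,\HH$, let $\Hyp^{p,q}_\F$ be the space of negative lines for a Hermitian form of signature $(p,q+1)$ over $\F$.

\begin{thm}\label{spaceforms}
Let $p,q\ge1$.
\begin{enumerate}
\item $\Hyp^{q+2,q}_\R$ has no compact Clifford-Klein form.
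\item $\Hyp^{p,q}_\C$ has a compact Clifford-Klein form if and only if $q=1$ and $p$ is even.
\item $\Hyp^{p,q}_\HH$ has no compact Clifford-Klein form.
\end{enumerate}
\end{thm}

The obstruction in \cite{KMT} is a divisibility condition on $p$. In (2) and (3) it leaves infinitely many $p$ for each $q$, and in (1) it leaves $\Hyp^{4,2}_\R$ and $\Hyp^{8,6}_\R$. Whether $\Hyp^{4,2}_\R$ has a compact form is asked in \cite[\S1]{KMT}, and Li \cite{Li} ruled out the case $\Gamma\subset G_{2(2)}$. As explained in \cite{KMT}, the negative answer disproves the conjecture that compact forms exist whenever local geometric fibrations do. We do not prove Kobayashi's conjecture in higher rank. In particular, we have nothing new to say about $\Hyp^{p,q}_\R$ for $p\ge q+3$.

The starting point is the sharpness theorem of \cite{KT}, which, as in that paper, is combined with the Morse Lemma of Kapovich, Leeb and Porti \cite{KLP}. We apply these results symmetrically to $\Gamma$ and $H$, and find that one limit set is an ovoid and the other is a spread. Closed ovoids and spreads were studied by Kramer and Van Maldeghem \cite{KV}, and Kramer \cite{Kr} decided their existence in the classical quadrangles by means of normal bundles. We claim no novelty for the topological obstructions in quadrangles, but include their short proofs. The space $\Hyp^{4,2}_\R$ does have spreads at infinity, and is excluded instead by comparing two measures on the limit set.

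Section~\ref{prelims} fixes notation and recalls known results. Section~\ref{general} contains the arguments that are valid in any rank. Section~\ref{existence} constructs compact forms, and Section~\ref{spreads} gives the obstructions to spreads. Theorem~\ref{main} is proved in Section~\ref{ranktwo}, and Theorem~\ref{spaceforms} in Section~\ref{forms}.

\section{Cartan projections and limit sets}\label{prelims}

\begin{notation}\label{cartan}
Fix compatible decompositions $G=KAN=K\exp(\ap)K$. Let $X=G/K$, with base point $o$, and define $\mu\colon G\to\ap$ by $g\in K\exp(\mu(g))K$. Then $\|\mu(g)\|=d(o,go)$ and $\mu(g^{-1})=\iota\mu(g)$, where the isometry $\iota$ is the opposition involution. It is well known (cf.~\cite{Ka}) that
\begin{equation}\label{lip}
\min_{k\in K}d(go,kg'o)=\|\mu(g)-\mu(g')\|,
\end{equation}
and hence that $\|\mu(ugv)-\mu(g)\|\le\|\mu(u)\|+\|\mu(v)\|$.
\end{notation}

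A compactly generated, closed subgroup $L$ carries the word metric $d(l,l')=|l^{-1}l'|$. It acts properly and cocompactly by isometries on a proper geodesic space $Z$, and the orbit map $l\mapsto lz_0$ is a quasi-isometry \cite[\S2]{CCMT}.

\begin{thm}[{\cite[Thm.~1.4]{KLP}}]\label{KLP}
Let $\theta$ be a nonempty, $\iota$-invariant set of simple roots, with associated parabolic subgroup $P_\theta$. Suppose that $L$ is $\alpha$-regular for every $\alpha\in\theta$. Then $Z$ is Gromov hyperbolic, and there is an equivariant embedding $\partial Z\to G/P_\theta$ that sends distinct points to opposite flags. If $l_nz_0\to x\in\partial Z$ and $l_n\in k_n\exp(\mu(l_n))K$ with $k_n\in K$, then $k_nP_\theta$ converges to the image of $x$.
\end{thm}

The image $\Lambda$ is the \emph{limit set}. We identify it with $\partial Z$, and write $l_n\to x$ for $l_nz_0\to x$.

\begin{thm}[{Buyalo--Lebedeva \cite[\S6]{BL}}]\label{BL}
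If $Z$ is a proper, geodesic, hyperbolic space with a cocompact isometry group, then its asymptotic dimension is $\dim\partial Z+1$. Thus $\asdim L=\dim\Lambda+1$ in Theorem~\ref{KLP}.
\end{thm}

\begin{rem}\label{dyn}
Suppose that $l_n\to x$ and $l_n^{-1}\to y$, and that flags $u_n$ converge to a flag opposite to $y$. Write $l_n=k_na_nk_n'$ with $a_n=\exp\mu(l_n)$. For large $n$, we have $k_n'u_n=v_nP_\theta$, where $v_n$ is bounded in the unipotent radical opposite to $P_\theta$, and $a_nv_na_n^{-1}\to e$. Therefore:
\begin{enumerate}
\item $l_nu_n\to x$;
\item $l_n=b_na_nb_n'$, where $b_n$ and $b_n'$ are bounded in $G$, and $b_n'u_n=P_\theta$.
\end{enumerate}
\end{rem}

\begin{notation}\label{classical}
Let $V=\F^{p,r}$ have a Hermitian form $\langle\,,\rangle$ of signature $(p,r)$, where $p\ge r\ge2$, and $p>r$ if $\F=\R$. Let $G$ be $\SO(p,r)$, $\SU(p,r)$ or $\Symp(p,r)$, and fix a $K$-invariant norm on $V$. The singular values of $g\in G$ are $e^{\pm\mu_1(g)},\dots,e^{\pm\mu_r(g)}$ and $1$, where $\mu_1\ge\dots\ge\mu_r\ge0$.

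Up to a factor, $\mu_r$ is a simple root. Its flags $x$ are the maximal totally isotropic subspaces $W_x$. The space $W_x^\perp$ contains no negative vector, and its null vectors lie in $W_x$. Two flags are opposite if and only if $W_x\cap W_y=0$. Let $Q\subset\PP(V)$ be the quadric of null lines. A \emph{spread} of $V$ is a compact set of flags $x$, such that the sets $\PP(W_x)$ partition $Q$.

If $L$ is $\mu_r$-regular, $l_n\to x$ and $l_n^{-1}\to y$, then the Cartan decomposition shows that
\begin{equation}\label{vectors}
v_n\to v\notin W_y^\perp\quad\Longrightarrow\quad \|l_nv_n\|\to\infty,\ \text{ and }[l_nv_n]\text{ accumulates only in }\PP(W_x).
\end{equation}
We also use this notation, with $r=3$, for $\C^7$ with a nondegenerate quadratic form. The statements about null vectors and \eqref{vectors} remain true.
\end{notation}

\section{General results on compact Clifford-Klein forms}\label{general}

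\begin{defn}
Closed subgroups $L$ and $H$ of $G$ are \emph{complementary} if $L$ acts properly and cocompactly on $G/H$. Equivalently, $L\times H$ acts properly and cocompactly on $G$ by $g\mapsto lgh^{-1}$, so the relation is symmetric.
\end{defn}

The following is the sharpness theorem of Kassel and Tholozan \cite{KT}. We need it for nondiscrete $L$, so we include a proof.

\begin{prop}\label{sharp}
If $L$ and $H$ are complementary, then $L$ has a compact, symmetric generating neighborhood $S$ of $e$, for which
\[
\|\mu(l)-\mu(h)\|\ge|l|-2\qquad\text{for all }l\in L,\ h\in H.
\]
\end{prop}

\begin{proof}
Let $B=\{u\in G:\|\mu(u)\|\le1\}$, and choose a compact set $C\supset K$ with $G=LCH$. By properness, $L\cap CBHC^{-1}$ is compact. Let $S$ be its union with its inverse. Put $f(g)=d(g^{-1}o,Ho)$, so that $f(gh)=f(g)$ for $h\in H$.

We claim that for each $g$ there is $u\in B$ with $f(gu)\le\max\{f(g)-1,0\}$. Moving from $g^{-1}o$ toward $Ho$, we find $g'$ with $d(g^{-1}o,g'^{-1}o)\le1$ and $f(g')\le\max\{f(g)-1,0\}$. By \eqref{lip}, we have $\|\mu(g)-\mu(g')\|=\|\mu(g^{-1})-\mu(g'^{-1})\|\le1$, so $u=g^{-1}kg'\in B$ for some $k\in K$. Since $f(gu)=f(g')$, the claim follows.

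Let $R=\|\mu(l)-\mu(h)\|$. By \eqref{lip}, $f(lc)\le R$ for some $c\in K$. Apply the claim to $lc$, and write $cu=sc'h'$ with $s\in L$, $c'\in C$, $h'\in H$. Then $s\in S$ and $f(lsc')=f(lcu)$. After $n=\lceil R\rceil$ such steps, we have $f(ls_1\cdots s_nc'')=0$ with $s_i\in S$ and $c''\in C$. So $ls_1\cdots s_n\in L\cap KHC^{-1}\subset S$, and $|l|\le n+1$.
\end{proof}

The next inequality replaces the usual computation of the cohomological dimension of $\Gamma$, which requires $H$ to be almost connected.

\begin{prop}\label{dim}
If $L$ and $H$ are complementary, then $\dim X\le\asdim L+\asdim H$.
\end{prop}

\begin{proof}
Write $G=LCH$ with $C$ open and relatively compact. By properness, there is $R\ge2$, such that each set $\{l\in L:g\in lCH\}$ has diameter at most $R$. Cover $L$ by uniformly bounded sets $U_i$, such that no set of diameter at most $R$ meets more than $\asdim L+1$ of them. The nerve $Y_L$ of the open cover $\{U_iCH\}$ of $G$ is a locally finite complex of dimension at most $\asdim L$. A partition of unity gives a map $\psi\colon G\to Y_L$.

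Choose $l_i\in U_i$. Define $\sigma\colon Y_L\to AN$ by letting $\sigma(t)o$ be the center of mass of the points $l_io$, weighted by the barycentric coordinates of $t$. In the same way, using the sets $\{h\in H: g\in LCh^{-1}\}$, we obtain $\chi\colon G\to Y_H$ and $\tau\colon Y_H\to AN$. There is a compact set $C_1$, such that
\[
\sigma\psi(g)\in lC_1\quad\text{and}\quad\tau\chi(g)\in hC_1\qquad\text{whenever } g\in lCh^{-1}.
\]
Hence the continuous map $c(g)=\sigma\psi(g)^{-1}\,g\,\tau\chi(g)$ has bounded image. Since $AN$ is contractible and $G$ retracts radially onto $K$, there is a homotopy $c_t$, with bounded image, from $c|_{AN}$ to the constant map $e$.

Because $L\times H$ acts properly on $G$, the homotopy
\[
AN\to X,\qquad g\mapsto\sigma\psi(g)\,c_t(g)\,\tau\chi(g)^{-1}o
\]
is proper, and so is the map $Y_L\times Y_H\to X$ given by $(t,t')\mapsto\sigma(t)\tau(t')^{-1}o$. Thus the homeomorphism $AN\to X$ is properly homotopic to a composition of proper maps $AN\to Y_L\times Y_H\to X$. So $Y_L\times Y_H$ has nonzero compactly supported cohomology in degree $\dim X$.
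\end{proof}

We use two facts from dimension theory \cite{HW}. First, $\dim(\Lambda\times[0,1])=\dim\Lambda+1$ for a compact metric space $\Lambda$. Second, an $n$-dimensional subset of an $n$-manifold has an interior point.

\begin{lem}\label{fill}
Let $L$ and $\Lambda$ be as in Theorem~\ref{KLP}, and let $L$ act on a compact manifold $Y$. Let $E\subset Y$ be a compact, invariant set that is a locally trivial bundle over $\Lambda$, whose fibers $E_x$ are closed, connected manifolds. Assume that
\begin{enumerate}
\item $\dim\Lambda+\dim E_x=\dim Y$; and
\item if $l_n\to x$, $l_n^{-1}\to y$ and $v\in Y\setminus E_y$, then $l_nv$ accumulates only in $E_x$.
\end{enumerate}
Then $E=Y$.
\end{lem}

\begin{proof}
By (1), some point of some fiber $E_x$ is interior to $E$. In a local trivialization, the homeomorphisms of $E_x$ act on a neighborhood of $E_x$ in $E$, and they are transitive on $E_x$. So $E$ is locally homeomorphic to $Y$ at every point of $E_x$. By invariance of domain, $E_x$ lies in the interior of $E$.

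Choose $l_n\to x$, and pass to a subsequence so that $l_n^{-1}\to y$. If $v\notin E_y$, then (2) gives $l_nv\in E$ for large $n$, so $v\in E$.
\end{proof}

\section{Existence of compact Clifford-Klein forms}\label{existence}

\begin{prop}\label{exist}
Assume that $G=\SO(2,2m)$ or $\SU(2,2m)$.
\begin{enumerate}
\item If $H$ is $\mu_2$-regular and its limit set is a spread, then $H$ is complementary to $\SO(1,2m)$ or $\SU(1,2m)$, respectively.
\item If $H$ is $(\mu_1-\mu_2)$-regular and its limit set is an ovoid, then $H$ is complementary to $\SU(1,m)$ or $\Symp(1,m)$, respectively.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V=\F^{2m,2}$, and let $L$ be the subgroup in question. Since $\mu(L)$ lies in the wall of the root for which $H$ is regular, $H$ acts properly on $G/L$. Up to a compact fiber, $G/L$ is a closed orbit $\mathcal O$ in a representation of $G$, as follows.

In (1), let $\mathcal O=\{v\in V:\langle v,v\rangle=-1\}$. Its limiting directions at infinity are null vectors.

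In (2), consider the conjugate-linear maps $J\colon V\to V$ for which the bilinear form $\langle Jv,w\rangle$ is skew-symmetric. As a real representation, they form ${\bigwedge}^2V$. Let $\mathcal O$ be the orbit of the structure $J$, with $J^2=-1$, that defines $L$. A limiting direction $J_\infty$ satisfies $J_\infty^2=0$, so its image is totally isotropic. Its rank is even, so $J_\infty=w_1\wedge w_2$, where $w_1,w_2$ span a totally isotropic plane.

We claim that for every limiting direction $w$, some $h\in H$ satisfies $\|hw\|<\|w\|$. By hypothesis, there is $x\in\Lambda$ that contains $w$ in (1), or is contained in the plane of $w$ in (2). Choose $h_n\in H$, such that $h_n^{-1}z_0$ tends to $x$ within bounded distance of a geodesic ray. The Gromov product of $h_nz_0$ and $h_nx$ at $z_0$ is then bounded, so we may assume that $h_n$ and $h_nx$ converge to distinct points of $\Lambda$. Remark~\ref{dyn}(2), applied to $l_n=h_n^{-1}$ and $u_n=h_nx$, gives
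\[
h_n=b_n'^{-1}\exp(-\mu(h_n))\,b_n^{-1},
\]
where $b_n,b_n'$ are bounded, and $b_n^{-1}x$ is the base flag. Let $e_1,e_2$ be weight vectors for $\mu_1,\mu_2$. In (1), $b_n^{-1}w$ lies in the span of $e_1$ and $e_2$, so $\|h_nw\|=O(e^{-\mu_2(h_n)})$. In (2), $b_n^{-1}w\in e_1\wedge e_1^\perp$, so $\|h_nw\|=O(e^{(\mu_2-\mu_1)(h_n)})$. This proves the claim.

If $H$ is not cocompact on $\mathcal O$, there are $v_n\in\mathcal O$, each of minimal norm in its $H$-orbit, with $\|v_n\|\to\infty$. We may assume that $v_n/\|v_n\|\to w$. For the element $h$ of the claim, we get $\|hv_n\|<\|v_n\|$ for large $n$, which is absurd.
\end{proof}

\section{Non-existence results on spreads}\label{spreads}

The Stiefel--Whitney classes, the rational Pontryagin classes, and the stable spherical fibration of a vector bundle depend only on the underlying stable topological microbundle. For the Pontryagin classes, this is Novikov's theorem \cite{No} (see also \cite{KS}).

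\begin{lem}[cf.~\cite{Kr}]\label{normal}
Suppose that a smooth manifold $Y$ is the total space of a locally trivial topological bundle, and that a fiber $\Sigma$ is a closed, smooth submanifold. Then the normal bundle of $\Sigma$ is stably trivial as a topological microbundle.
\end{lem}

\begin{proof}
A neighborhood of $\Sigma$ is homeomorphic to $\Sigma\times U$, with $U$ open in the base. For $k=\dim\Sigma$, the space $U\times\R^k$ is homeomorphic to an open subset of $Y$, so it is a manifold. Hence $\Sigma\times\{0\}$ has a neighborhood $\Sigma\times\R^{\dim Y}$ in $Y\times\R^k$. Comparing tangent microbundles, we see that $TY|_\Sigma$ and $T\Sigma$ are stably isomorphic as microbundles.
\end{proof}

\begin{cor}\label{top}
Suppose that $\F^{p,r}$ has a spread, where $p\ge r\ge2$. Then $p$ is even and $\F\ne\HH$. If $\F=\C$, then $r=2$.
\end{cor}

\begin{proof}
The spread makes $Q$ a locally trivial bundle with fiber $\PP(W)=\F P^{r-1}$. The quadric $Q$ is a two-sided hypersurface in $\PP(V)$. So the normal bundle of $\PP(W)$ in $Q$ is stably $\operatorname{Hom}_\F(\tau,V/W)$, where $\tau$ is the tautological line bundle. As a real bundle, this is $p\tau$.

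Let $t$ generate the cohomology ring of $\F P^{r-1}$ (mod $2$, if $\F=\R$). Over $\R$, we have $w_1(p\tau)=pt$. Over $\C$, we have $w_2(p\tau)=pt \bmod 2$ and $p_1(p\tau)=pt^2$. Over $\HH$, we have $p_1(p\tau)=\pm2pt$. By Lemma~\ref{normal}, these classes vanish.
\end{proof}

The space $\R^{4,3}$ does have spreads, but none of them is a limit set. Estimating Lebesgue measure on shadows is an idea used by Pozzetti, Sambarino and Wienhard \cite{PSW} to compute critical exponents. Here we play two such estimates against each other.

\begin{prop}\label{volume}
For $r\ge2$, the limit set of a $\mu_r$-regular subgroup $L$ of $\SO(r+1,r)$ is not a spread.
\end{prop}

\begin{proof}
Suppose that $\Lambda$ is a spread. By Corollary~\ref{top}, $r$ is odd. Write $V=\R^{r+1}\oplus\R^r$, and fix a unit vector $e\in\R^r$. Each $W_x$ contains exactly one vector of the form $(a,e)$, and $x\mapsto a$ is a homeomorphism $\Lambda\to S^r$. For $g\in L$ and $y\in\Lambda$, let $J(g,y)$ be the Euclidean Jacobian of $g\colon W_y\to W_{gy}$.

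\step{Step 1}{The measures $\nu_y$.} The set $A_y$ of positive lines in $W_y^\perp$ is an affine space over $W_y$: represent each line by a vector of norm $\langle v,v\rangle=1$ in a chosen one of the two cosets of $W_y$ that contain such vectors. So $A_y$ carries a Lebesgue measure, and $g\colon A_y\to A_{gy}$ has Jacobian $J(g,y)$. Define
\[
\pi_y\colon\Lambda\setminus\{y\}\to A_y,\qquad \pi_y(x)=W_x^\perp\cap W_y^\perp .
\]
This map is injective. For if $\pi_y(x)=\pi_y(x')=\ell$ with $x\neq x'$, then $W_x,W_{x'},W_y$ are pairwise transverse, maximal totally isotropic subspaces of $\ell^\perp\cong\R^{r,r}$. Two of them belong to the same one of the two families of such subspaces. Their intersection then has dimension congruent to $r$ mod $2$, so it is nonzero.

By invariance of domain, $\pi_y$ is an open embedding. Let $\nu_y$ be the pullback of Lebesgue measure. It is finite on compact subsets of $\Lambda\setminus\{y\}$, and
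\begin{equation}\label{nu}
\nu_{gy}(gB)=J(g,y)\,\nu_y(B).
\end{equation}

\step{Step 2}{The measures $m_{y,\varphi}$.} The map
\[
V\setminus W_y\to\R\times W_y^*,\qquad v\mapsto\bigl(\langle v,v\rangle,\ \langle v,\cdot\rangle|_{W_y}\bigr)
\]
is a submersion. For nonzero $\varphi\in W_y^*$, its fiber $M_{y,\varphi}$ over $(0,\varphi)$ is an $r$-manifold. Give it the volume obtained by dividing the volume form of $V$ by the Euclidean volume form of $\R\times W_y^*$.

For $x\ne y$, the space $W_x$ meets $M_{y,\varphi}$ in exactly one point. Since $\Lambda$ is a spread, this defines a homeomorphism $\Lambda\setminus\{y\}\to M_{y,\varphi}$. Let $m_{y,\varphi}$ be the pullback of the volume. The element $g$ preserves the volume of $V$, and $\varphi\mapsto g\varphi=\varphi\circ g^{-1}$ has Jacobian $J(g,y)^{-1}$. Multiplication by $t>0$ scales the volume of $V$ by $t^{2r+1}$, and that of $\R\times W_y^*$ by $t^{r+2}$. Therefore
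\begin{equation}\label{m}
m_{gy,g\varphi}(gB)=J(g,y)\,m_{y,\varphi}(B),\qquad m_{y,t\varphi}=t^{r-1}m_{y,\varphi}.
\end{equation}

\step{Step 3}{Uniform bounds.} Fix a visual metric $d$ on $\Lambda=\partial Z$, with parameter $a>1$, and write $B(x,s)$ for its open balls. For each $\varepsilon>0$, there are $c_1,c_2>0$, such that
\begin{equation}\label{bounds}
m_{y,\varphi}\bigl(\Lambda\setminus B(y,\varepsilon)\bigr)\le c_1\ \text{ if }\|\varphi\|=1,\qquad
\nu_y\bigl(B(x,\varepsilon)\bigr)\ge c_2\ \text{ if }d(x,y)\ge\varepsilon .
\end{equation}
For the first bound, note that the corresponding vectors of $M_{y,\varphi}$ are uniformly bounded, by compactness, and that $K$ is transitive on the pairs $(W_y,\varphi)$ with $\|\varphi\|=1$.

It suffices to prove the second bound for $(x',y')$ near a given pair $(x,y)$. Choose a closed disk $\Delta\subset B(x,\varepsilon/2)$ with $x$ in its interior. If we identify $A_{y'}$ with $A_y$ by an element of $K$ near the identity, then $\pi_{y'}|_\Delta$ is uniformly close to the embedding $\pi_y|_\Delta$. By degree theory, its image contains a fixed ball around $\pi_y(x)$. Since $\Delta\subset B(x',\varepsilon)$, the bound follows.

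\step{Step 4}{Comparison.} Fix $y\in\Lambda$, a unit covector $\varphi\in W_y^*$, and a compact set $D\subset\Lambda\setminus\{y\}$ with nonempty interior. For $x\in D$ and small $s>0$, let $z$ be the point at distance $\log_a(1/s)$ from $z_0$ on a ray toward $x$. Choose $g=g_{x,s}\in L$ with $g^{-1}z_0$ at uniformly bounded distance from $z$.

For $x'\in B(x,s)$, a geodesic from $y$ to $x'$ passes uniformly close to $z$. Also, when the Gromov product $(x|x')_z$ is large, it equals $(x|x')_{z_0}-\log_a(1/s)$, up to a bounded error. So there is $\varepsilon>0$, independent of $x$ and $s$, with
\[
gB(x,s)\subset\Lambda\setminus B(gy,\varepsilon)\qquad\text{and}\qquad gB(x,s/2)\supset B(gx,\varepsilon).
\]
As $s\to0$, the elements $g_{x,s}^{-1}$ accumulate only at points $x'\in D$, and $W_y\cap W_{x'}^\perp=0$ for such $x'$. By \eqref{vectors}, the least expansion of $g_{x,s}$ on $W_y$ tends to infinity. Hence
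\[
\eta(s)=\sup_{x\in D}\|g_{x,s}\varphi\|\longrightarrow0 .
\]
From \eqref{nu}, \eqref{m} and \eqref{bounds}, we obtain
\[
m_{y,\varphi}\bigl(B(x,s)\bigr)\le\frac{c_1\,\eta(s)^{r-1}}{J(g,y)}\le\frac{c_1}{c_2}\,\eta(s)^{r-1}\,\nu_y\bigl(B(x,s/2)\bigr).
\]
Sum over a maximal $s$-separated subset of $D$. The balls $B(x,s)$ cover $D$, while the balls $B(x,s/2)$ are disjoint and lie in a fixed compact subset of $\Lambda\setminus\{y\}$. Letting $s\to0$, we get $m_{y,\varphi}(D)=0$, since $r>1$. This is impossible, because $D$ has nonempty interior.
\end{proof}

\section{Non-existence results in real rank two}\label{ranktwo}

\begin{notation}
In this section, $G$ has real rank two. Let $\Fl$ be the full flag manifold, so $\dim\Fl=\dim X-2$. Let $\Fl_1,\Fl_2$ be the flag manifolds of the simple roots $\alpha_1,\alpha_2$. Their elements are the vertices of the Tits building, whose edges are the elements of $\Fl$. The fiber of $\Fl\to\Fl_i$ is a sphere, of dimension $m_i\ge1$.

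In type $B_2$ or $BC_2$, the building is a generalized quadrangle: opposite vertices are at distance $4$, and $\dim\Fl=2(m_1+m_2)$. In type $G_2$, opposite vertices are at distance $6$, and $\dim\Fl=6m_1=6m_2$.
\end{notation}

Step 1 of the next proof is akin to Kassel's theorem \cite{Ka} that, in corank one, $\mu(\Gamma)$ lies on one side of $\mu(H)$, up to $\iota$.

\begin{prop}\label{sides}
Suppose that $L$ and $H$ are complementary and noncompact. Then $G$ is not of type $A_2$, and the simple roots can be numbered so that $L$ is $\alpha_1$-regular and $H$ is $\alpha_2$-regular.
\end{prop}

\begin{proof}
Use the generating sets that Proposition~\ref{sharp} provides for both groups, and let $\delta$ bound $\|\mu\|$ on them. Choose $R>3\delta+2$. For $l\in L$, put
\[
D_l=\bigl\{v\in\ap:\|v-\mu(l)\|<(|l|-2)/3\bigr\},\qquad U_L=\bigcup_{|l|\ge R}D_l,
\]
and define $U_H$ similarly. By Proposition~\ref{sharp}, $U_L$ is disjoint from $U_H$. It is also disjoint from the closed $\delta$-neighborhood $E_H$ of $\mu(H)$ in $\ap$, which is path connected, is unbounded, and contains $0$. All of these sets are $\iota$-invariant, and $D_l$ leaves every bounded set as $|l|\to\infty$.

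For $|l|\ge R$, let $\Omega(l)$ be the component of $U_L$ that contains $D_l$. Then $\Omega(l^{-1})=\iota\Omega(l)$, and $\Omega(l)$ is constant along any path in the Cayley graph on which $|l|\ge R$.

\step{Step 1}{There is a component $\Omega$, such that $\Omega(l)\in\{\Omega,\iota\Omega\}$ whenever $|l|\ge2R$. If $\Omega\ne\iota\Omega$, then $\asdim L\le1$.}
Let $|l|\ge2R$, and let $l'$ be so long that $|ll'|\ge R$ and $\mu(ll')\in D_{l'}$. Then $\Omega(ll')=\Omega(l')$. Let $(l'_t)$ be a geodesic from $e$ to $l'$. If $|ll'_t|\ge R$ for all $t$, then $\Omega(l)=\Omega(l')$. Otherwise, $d(l^{-1},l'_t)<R$ for some $t$. We can then go from $l^{-1}$ to $l'_t$, and on to $l'$, through elements of length at least $R$, so $\iota\Omega(l)=\Omega(l')$. Any two elements can be compared with a single $l'$, so the first assertion follows.

Suppose that $\Omega\ne\iota\Omega$. Let $l_1,l_2$ have length at least $2R$, with $\Omega(l_1)=\Omega(l_2)$, and take a very long $l'$ with the same component. For $l=l_j^{-1}$, the first alternative fails, so $l_1$ and $l_2$ lie within $R$ of one geodesic from $e$. Thus $d(l_1,l_2)\le\bigl||l_1|-|l_2|\bigr|+4R$. So $L$ is the union of a bounded set and two sets that embed quasi-isometrically in $\R$, and $\asdim L\le1$.

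\step{Step 2}{Separation.} The quotient $\ap/\iota$ is a plane sector. Let $\Omega_L$ be the image of $\Omega$ in it, and define $\Omega_H$ similarly. These sets are disjoint, unbounded and path connected.

The set $\Omega_L$ cannot meet both sides of the sector, since a path joining the two sides must meet the image of $E_H$. The same holds for $\Omega_H$. Furthermore, $\Omega_L$ and $\Omega_H$ cannot both meet one side in unbounded sets. Otherwise, a point of $\Omega_H$ on that side would lie between two points of $\Omega_L$, and a path in $\Omega_L$ joining those two would separate it from infinity. So the sides can be numbered so that $\Omega_L$ has bounded intersection with the first, and $\Omega_H$ has bounded intersection with the second.

If $G$ is not of type $A_2$, then $\iota$ is trivial, and the sides are the walls. For all long $l$, the set $D_l$ misses the wall of $\alpha_1$. This means that $L$ is $\alpha_1$-regular. Likewise, $H$ is $\alpha_2$-regular.

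\step{Step 3}{Type $A_2$.} Here one side is the image of both walls, and the other is the fixed ray of $\iota$. Interchanging $L$ and $H$ if necessary, we find that $H$ is regular for both roots, and that $U_L$ misses the fixed ray, once $R$ is increased. Then $\Omega\ne\iota\Omega$, so $\asdim L\le1$. By \ref{dim} and \ref{BL}, the limit set of $H$ in $\Fl$ has dimension at least $\dim X-2=\dim\Fl$, so it has an interior point. But every nonempty open subset of $\Fl$ contains two distinct flags that share a vertex, and these are not opposite.
\end{proof}

Dimension bounds like those in the next proof appear in \cite[\S8]{GW}.

\begin{prop}\label{full}
In the setting of Proposition~\ref{sides}, let $\Lambda_i\subset\Fl_i$ be the two limit sets. Then $\dim\Lambda_i=\frac12\dim\Fl$ for $i=1,2$. In type $B_2$ or $BC_2$, each vertex of the other type is incident with exactly one element of $\Lambda_i$.
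\end{prop}

\begin{proof}
By \ref{dim} and \ref{BL}, we have $\dim\Lambda_1+\dim\Lambda_2\ge\dim\Fl$. So, for the first assertion, it suffices to show that $\dim\Lambda_i\le\frac12\dim\Fl$.

In type $G_2$, the vertices at distance $2$ from $x\in\Fl_i$ form a manifold of dimension $2m_1$, and these manifolds form a bundle over $\Fl_i$. For opposite vertices, they are disjoint subsets of $\Fl_i$. Hence $\dim\Lambda_i+2m_1\le\dim\Fl_i=5m_1$, as required.

In a quadrangle, let $\{i,j\}=\{1,2\}$, and let $E_x\subset\Fl_j$ be the sphere of neighbors of $x\in\Lambda_i$. These spheres are pairwise disjoint, so their union $E$ is a bundle over $\Lambda_i$. Hence $\dim\Lambda_i+m_i\le\dim\Fl_j=2m_i+m_j$, as required.

Equality must now hold, which is hypothesis (1) of Lemma~\ref{fill}. For hypothesis (2), note that a vertex $v\in\Fl_j\setminus E_y$ has a neighbor $u$ that is opposite to $y$. We have $l_nu\to x$ by \ref{dyn}(1), so every limit of $l_nv$ is incident with $x$. Therefore $E=\Fl_j$.
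\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
Proposition~\ref{exist} shows that (2) implies (3), and (3) obviously implies (1).

Assume (1). Then $\Gamma$ and $H$ are complementary and noncompact, so Propositions~\ref{sides} and~\ref{full} apply, and $G$ is not of type $A_2$. We go through the remaining groups. In Cases 1--4, Proposition~\ref{full} shows that each of $\Fl_1$ and $\Fl_2$ is a locally trivial bundle whose fibers are spheres of neighbors of vertices. By Lemma~\ref{normal}, the normal bundles of these spheres are stably topologically trivial.

\step{Case 1}{Assume that $G$ is $\SO(2,n)$, $\SU(2,n)$ or $\Symp(2,n)$.} One limit set is an ovoid, and the other is a spread. By Corollary~\ref{top}, $n$ is even and $G\ne\Symp(2,n)$. So (2) holds. It remains to exclude the other cases.

\step{Case 2}{Assume that $G=\SO(5,\C)$.} One flag manifold is the quadric in $\C P^4$, and its spheres are projective lines. The normal bundle of a line has degree $3-2=1$, so $w_2\ne0$. This is a contradiction.

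\step{Case 3}{Assume that $G=\SO^*(10)$.} One flag manifold is the set $Q\subset\HH P^4$ of null lines of a skew-Hermitian form, and its spheres are lines $\HH P^1$. The normal bundle of $Q$ in $\HH P^4$ is the adjoint bundle $\operatorname{ad}\tau$, of rank $3$. So the normal bundle of $\HH P^1$ in $Q$ is stably $3\tau-\operatorname{ad}\tau$. Since $p_1(\operatorname{ad}\tau)=2p_1(\tau)$, its first Pontryagin class is $p_1(\tau)\ne0$. This is a contradiction.

\step{Case 4}{Assume that $G=E_{6(-14)}$.} Here $\{m_1,m_2\}=\{6,9\}$. The flag manifold $Y$ of dimension $24$ is the orbit of $K=\Spin(10)\cdot\mathrm U(1)$, in the half-spin module $\C^{16}$, through a unit vector of the spin module $\R^{16}$ of $\Spin(9)$. Thus $Y=\Spin(10)/\Spin(7)$ is the unit sphere bundle $\pi\colon Y\to S^9$ of
\[
\xi=\Spin(10)\times_{\Spin(9)}\R^{16}
\]
(see \cite{FKM}, where $Y$ appears as a focal manifold).

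The Bruhat cells of $Y$ have dimensions $0,9,15,24$, and a sphere of neighbors $\Sigma\subset Y$ is the $9$-skeleton. So $\pi|_\Sigma$ is a homotopy equivalence. Since $TY\oplus\R\cong\pi^*(TS^9\oplus\xi)$, the normal bundle of $\Sigma$ is stably $\pi^*\xi$. But $\xi$ is the nonzero element of $\widetilde{KO}(S^9)=\pi_8(\mathrm O)=\mathbb Z/2$ \cite{ABS}, and the $J$-homomorphism is injective on $\pi_8(\mathrm O)$ \cite[Thm.~1.1]{Ad}. So the spherical fibration of $\xi$ is stably nontrivial, a contradiction.

\step{Case 5}{Assume that $G$ is $G_{2(2)}$ or $G_2(\C)$.} The group $G$ preserves a quadratic form on $V=\R^{4,3}$ or $\C^7$. If $\alpha$ and $\beta$ are the short and long simple roots, then the positive weights of $V$ are $2\alpha+\beta$, $\alpha+\beta$ and $\alpha$. The flag manifold of $\alpha$ is the quadric $Q$. The stabilizer of the highest weight line also stabilizes the sum of the positive weight spaces. This gives an equivariant map from $x\in Q$ to a totally isotropic $3$-plane $W_x\supset x$, and opposite points give transverse planes.

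Let $L$ be the one of $\Gamma$ and $H$ that is $\alpha$-regular, with limit set $\Lambda\subset Q$. Since $\mu_3=\alpha$, it is a $\mu_3$-regular subgroup of $\SO(V)$, with limit set $\{W_x:x\in\Lambda\}$. By Proposition~\ref{full},
\[
\dim\Lambda+\dim\PP(W_x)=3m_1+2m_1=\dim Q .
\]
So Lemma~\ref{fill} and \eqref{vectors} show that this limit set is a spread. For $G_{2(2)}$, this contradicts Proposition~\ref{volume}.

For $G_2(\C)$, we obtain a bundle $Q\to\Lambda$ with fiber $\C P^2$, and the inclusion $\Lambda\subset Q$ is a section. We use rational \v Cech cohomology. The ring $H^*(Q)$ is $\mathbb Q[t]/(t^6)$, where $t$ is the hyperplane class, and it restricts onto the cohomology of the fiber. By the Leray--Hirsch theorem, $\Lambda$ has the cohomology of $S^6$. The restriction $H^*(Q)\to H^*(\Lambda)$ is onto, because $\Lambda$ is a section. But it kills $t$, because $H^2(\Lambda)=0$. This is a contradiction.
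\end{proof}

\section{Non-existence of compact pseudo-Riemannian space forms}\label{forms}

\begin{proof}[{\bf Proof of Theorem~\ref{spaceforms}}]
For $p\le q$, there is no compact form, by the Calabi--Markus phenomenon \cite[Cor.~4.4]{Ko89}. For even $p$, a cocompact lattice in $\Symp(1,p/2)$ gives a compact form of $\Hyp^{p,1}_\C$ \cite{Ko89}.

Now let $r=q+1\le p$, with $p=r+1$ if $\F=\R$, and use Notation~\ref{classical}. Suppose that $\Gamma\subset G$ acts properly and cocompactly on $\Hyp^{p,q}_\F=G/H$. Since $\mu(H)$ is the wall $\{\mu_r=0\}$, Proposition~\ref{sharp} shows that $\Gamma$ is $\mu_r$-regular, as was observed in \cite{KT}.

We claim that its limit set is a spread. The subspaces $W_x$ are pairwise transverse, so we need only show that they cover $Q$. Given $[w]\in Q$, choose $v_n$ with $\langle v_n,v_n\rangle=-1$ and $[v_n]\to[w]$. By cocompactness, $v_n=\gamma_nu_n$, with $\gamma_n\in\Gamma$ and $u_n$ bounded. The sequence $\gamma_n$ is unbounded, so we may assume that $\gamma_n\to x$, $\gamma_n^{-1}\to y$ and $u_n\to u$. The vector $u$ is negative, so it is not in $W_y^\perp$. Hence $w\in W_x$, by \eqref{vectors}.

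Conclusion (1) now follows from Proposition~\ref{volume}, and conclusions (2) and (3) follow from Corollary~\ref{top}.
\end{proof}

\begin{thebibliography}{CCMT}

\bibitem[Ad]{Ad} J.~F.~Adams, On the groups $J(X)$, IV, \emph{Topology} 5 (1966), 21--71.

\bibitem[ABS]{ABS} M.~F.~Atiyah, R.~Bott and A.~Shapiro, Clifford modules, \emph{Topology} 3, suppl.~1 (1964), 3--38.

\bibitem[BL]{BL} S.~Buyalo and N.~Lebedeva, Dimensions of locally and asymptotically self-similar spaces, \emph{St.~Petersburg Math.~J.} 19 (2008), 45--65.

\bibitem[CCMT]{CCMT} P.-E.~Caprace, Y.~Cornulier, N.~Monod and R.~Tessera, Amenable hyperbolic groups, \emph{J.~Eur.\ Math.\ Soc.} 17 (2015), 2903--2947.

\bibitem[FKM]{FKM} D.~Ferus, H.~Karcher and H.-F.~M\"unzner, Cliffordalgebren und neue isoparametrische Hyperfl\"achen, \emph{Math.~Z.} 177 (1981), 479--502.

\bibitem[GW]{GW} O.~Guichard and A.~Wienhard, Anosov representations: domains of discontinuity and applications, \emph{Invent.\ Math.} 190 (2012), 357--438.

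\bibitem[HW]{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension Theory}, Princeton Univ.\ Press, 1941.

\bibitem[IW]{IW} A.~Iozzi and D.~Witte Morris, Tessellations of homogeneous spaces of classical groups of real rank two, \emph{Geom.\ Dedicata} 103 (2004), 115--191.

\bibitem[KLP]{KLP} M.~Kapovich, B.~Leeb and J.~Porti, A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings, \emph{Geom.\ Topol.} 22 (2018), 3827--3923.

\bibitem[Ka]{Ka} F.~Kassel, Proper actions on corank-one reductive homogeneous spaces, \emph{J.~Lie Theory} 18 (2008), 961--978.

\bibitem[KMT]{KMT} F.~Kassel, Y.~Morita and N.~Tholozan, Compact quotients of homogeneous spaces and homotopy theory of sphere bundles, arXiv:2601.05857.

\bibitem[KT]{KT} F.~Kassel and N.~Tholozan, Sharpness of proper and cocompact actions on reductive homogeneous spaces, arXiv:2410.08179.

\bibitem[KS]{KS} R.~Kirby and L.~Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Princeton Univ.\ Press, 1977.

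\bibitem[Ko1]{Ko89} T.~Kobayashi, Proper action on a homogeneous space of reductive type, \emph{Math.\ Ann.} 285 (1989), 249--263.

\bibitem[Ko2]{Ko01} T.~Kobayashi, Discontinuous groups for non-Riemannian homogeneous spaces, in \emph{Mathematics Unlimited---2001 and Beyond}, Springer, 2001, 723--747.

\bibitem[Kr]{Kr} L.~Kramer, Compact ovoids in quadrangles II: the classical quadrangles, \emph{Geom.\ Dedicata} 79 (2000), 179--188.

\bibitem[KV]{KV} L.~Kramer and H.~Van Maldeghem, Compact ovoids in quadrangles I: geometric constructions, \emph{Geom.\ Dedicata} 78 (1999), 279--300.

\bibitem[Ku]{Kul} R.~Kulkarni, Proper actions and pseudo-Riemannian space forms, \emph{Adv.\ Math.} 40 (1981), 10--51.

\bibitem[Li]{Li} K.~Li, A topological obstruction for Anosov representations into $\mathrm{PO}(p,q)$, arXiv:2610.20197.

\bibitem[No]{No} S.~P.~Novikov, Topological invariance of rational Pontrjagin classes, \emph{Dokl.\ Akad.\ Nauk SSSR} 163 (1965), 298--300.

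\bibitem[OW]{OW} H.~Oh and D.~Witte, Compact Clifford-Klein forms of homogeneous spaces of $\SO(2,n)$, \emph{Geom.\ Dedicata} 89 (2002), 25--57.

\bibitem[PSW]{PSW} M.~B.~Pozzetti, A.~Sambarino and A.~Wienhard, Anosov representations with Lipschitz limit set, \emph{Geom.\ Topol.} 27 (2023), 3303--3360.

\end{thebibliography}

\end{document}
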